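\documentclass[11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}\newcommand{\bG}{\mathbf G}\newcommand{\bK}{\mathbf K}
\newcommand{\cF}{\mathcal F}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}\newcommand{\fa}{\mathfrak a}
\newcommand{\Var}{{\rm Var}}\newcommand{\Fix}{{\rm Fix}}\newcommand{\Ad}{{\rm Ad}}
\newcommand{\vol}{{\rm vol}}\newcommand{\SL}{{\rm SL}}\newcommand{\Sp}{{\rm Sp}}
\newcommand{\op}{{\rm op}}\newcommand{\HS}{{\rm HS}}
\newcommand{\IND}{\mathbf 1}\newcommand{\bs}{\backslash}\newcommand{\e}{\varepsilon}
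\title{Quantum ergodicity with a power saving on congruence quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove quantum ergodicity with a polynomial rate for Hecke eigenforms on the congruence quotients of any simply connected, almost $\Q$-simple group with non-compact real points. The quantum variance saves a power of the eigenvalue or of the weight, and at the same time a power of the level, uniformly over bounded measurable observables. For cusp forms, power savings were previously known only for forms of ${\rm GL}_2$.

The proof uses neither $L$-functions nor a classical flow. It adapts a trace identity of Bordenave, Letrouit and Sabri for Schreier graphs, and applies it to Hecke operators at many primes.

As an application, the mass equidistribution conjectured by Cogdell and Luo for Siegel cusp forms holds in every degree, at a polynomial rate, outside a set of eigenforms of polynomially small density. The zero divisors of the same forms equidistribute.
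\end{abstract}

\tableofcontents

\section{Introduction and main results}

On a compact manifold with ergodic geodesic flow, the quantum ergodicity theorem of Shnirelman, Zelditch and Colin de Verdi\`ere says that almost all Laplace eigenfunctions equidistribute. The speed of this convergence is measured by the quantum variance
\begin{equation}\label{e:classical}
\frac1{\#\{j:\lambda_j\le T^2\}}\sum_{\lambda_j\le T^2}\bigl|\langle\varphi_j,a\varphi_j\rangle-\langle a\rangle\bigr|^2,
\end{equation}
where $(\varphi_j)$ is an orthonormal eigenbasis with eigenvalues $(\lambda_j)$ and $\langle a\rangle$ is the mean of the observable $a$. In negative curvature \eqref{e:classical} is expected to decay like a power of $T$ \cite{FP}. The general bound is still the estimate $O(1/\log T)$ of Zelditch \cite{Z}, see also \cite{Sch}. Accordingly, equidistribution is known on balls of logarithmic radius \cite{Han,HR}.

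Going from a logarithm to a power is a problem even on arithmetic manifolds, where one may choose a basis of Hecke eigenfunctions. It was solved for the modular surface by Luo and Sarnak \cite{LS95,LS03}, and there is now a precise theory for ${\rm GL}_2$ and its inner forms, see for instance \cite{Jung,Nel,HT}. Its tools are multiplicative Fourier coefficients, the theta correspondence and the triple product formula. To our knowledge no power saving was known for cusp forms on any other group, for example on congruence hyperbolic manifolds of dimension at least $4$, or for $\SL_3(\Z)$. The measure rigidity approach to arithmetic quantum unique ergodicity \cite{Lin,SV} controls every eigenfunction but gives no rate. When the eigenvalue is bounded and the volume grows, quantum ergodicity was proved in rank one in \cite{LMS,ABL} and for most compact higher rank spaces in \cite{BMMP}. These proofs propagate for a time at most logarithmic in the volume, and do not give a power saving.

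For holomorphic forms in several variables even the qualitative statement was missing. Cogdell and Luo \cite{CL} conjectured that the mass of Siegel Hecke eigenforms of degree $n$ equidistributes as the weight grows, and proved this for the average of the masses over a basis. For $n=1$ the conjecture is a theorem of Holowinsky and Soundararajan \cite{HS}. For $n=2$, J\"a\"asaari, Lester and Saha \cite{JLS} proved it for Saito--Kurokawa lifts, a family of density zero, under the generalized Riemann hypothesis. We refer to \cite[Section 1]{JLS} for the other partial results, which concern Ikeda lifts and special test functions.

In this paper we obtain a power saving on congruence quotients of arbitrary rank, compact or not. A single estimate covers Maass forms and holomorphic forms, and it is uniform in the congruence subgroup. The starting point is an observation made by Bordenave, Letrouit and Sabri \cite{BLS} on Schreier graphs. If $s$ is an element of a group algebra acting through a permutation representation $\rho$, then the trace of $\bar a\rho(s)a\rho(s)^*$ equals $\langle a,\rho(|s|^2)a\rangle$, up to the contribution of fixed points. Here $|s|^2$ is the \emph{pointwise} square, so the main term can be bounded by representation theory. We prove a version of this identity for Hecke operators and sum it over polynomially many primes.

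\subsection{Setup}\label{s:setup}

\paragraph{Congruence quotients.} Let $\bG\subset\SL_m$ be a connected, simply connected, almost $\Q$-simple algebraic group over $\Q$, and assume that $G=\bG(\R)$ is not compact. Examples are $\SL_n$, $\Sp_{2n}$, the norm one groups of central division algebras split at infinity, and the spin groups which define arithmetic hyperbolic manifolds. We have $\bG={\rm Res}_{E/\Q}\mathbf H$ for a number field $E$ and an absolutely almost simple group $\mathbf H$. Thus $G$ is the product of the connected groups $G_v=\mathbf H(E_v)$ over the archimedean places $v$. We write $\fg$ for its Lie algebra and $g_v\in G_v\subset G$ for the components of $g\in G$.

Fix a scalar product on $\R^m$ for which $G$ is stable under transposition, and let $\|\cdot\|$ be the associated Hilbert--Schmidt norm. The orthogonal elements of $G$ form a maximal compact subgroup $K$, and we set $d=\dim G/K$. If $g$ has singular values $e^{s_1},\dots,e^{s_m}$, we put
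$$|g|=(s_1^2+\dots+s_m^2)^{1/2},\qquad |g|_v=|g_v|.$$
This is the distance from $K$ to $gK$ in $G/K$. In particular $|\cdot|$ is subadditive and symmetric, $|g|_v\le|g|$, and $|e^Y|\le\|Y\|$ for $Y\in\fg$.

Let $\Gamma_1=\bG(\Q)\cap\SL_m(\Z)$ and let $\Gamma(N)$ be the kernel of reduction modulo $N$ on $\Gamma_1$. Throughout, $\Gamma\subset\Gamma_1$ is a congruence subgroup. Its \emph{level} is the least $N$ such that $\Gamma(N)\subset\Gamma$. We set
$$X=\Gamma\bs G,\qquad V=[\Gamma_1:\Gamma],\qquad \langle a\rangle=\frac1V\int_Xa,\qquad\langle\varphi,\psi\rangle=\int_X\bar\varphi\psi,$$
with Haar measure normalized so that $\vol(X)=V$. Since $V\le N^{m^2}$, saving a power of $N$ also saves a power of the volume.

Unless indicated by a subscript, implied constants depend only on $\bG\subset\SL_m$ and on the choices fixed with it, and never on $\Gamma$. The same holds for the positive constants $c$ and $C$, which may change from line to line.

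\paragraph{Hecke eigenforms and quantum variance.} Let $K_p=\bG(\Q_p)\cap\SL_m(\Z_p)$, let $\bK=\prod_pK_p$, and let $\bK_\Gamma$ be the closure of $\Gamma$ in $\bK$. By strong approximation \cite[Theorem 7.12]{PR},
$$X=\bG(\Q)\bs\bG(\A)/\bK_\Gamma,$$
and $\bK_\Gamma$ has $K_p$ as a direct factor for $p\nmid N$. Let $\cP$ be the set of primes $p$ such that $\bG$ splits over $\Q_p$ and its closure in $\SL_m$ over $\Z_p$ is reductive. The second condition removes finitely many primes, so $\cP$ has positive density by Chebotarev's theorem.

For $p\in\cP$, let $\mathcal H_p$ be the commutative convolution algebra of compactly supported bi-$K_p$-invariant functions on $\bG(\Q_p)$, with $\vol(K_p)=1$. We denote by $\rho$ the action by right translation. Thus $\rho(f)\varphi(x)=\int_Gf(g)\varphi(xg)\,dg$ for $f\in C_c(G)$, and $\mathcal H_p$ acts on $L^2(X)$ in the same way if $p\nmid N$. These Hecke operators are normal, commute with each other and commute with $\rho(f)$.

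A \emph{Hecke eigenform} is a joint eigenfunction $\varphi\in L^2(X)$ of the algebras $\mathcal H_p$, for $p\in\cP$ and $p\nmid N$. It is \emph{cuspidal} if its constant terms along all proper $\Q$-parabolic subgroups vanish, an empty condition when $X$ is compact. Let $\Pi_\varphi$ be the orthogonal projection of $L^2(X)$ onto the joint eigenspace containing $\varphi$. For an orthonormal family $\cF$ of Hecke eigenforms and $a\in L^\infty(X)$, we define
\begin{equation}\label{e:var}
\Var(\cF,a)=\sum_{\varphi\in\cF}\bigl\|\Pi_\varphi(a\varphi)-\langle a\rangle\varphi\bigr\|_2^2
\ \ge\ \sum_{\varphi\in\cF}\bigl|\langle\varphi,a\varphi\rangle-\langle a\rangle\bigr|^2 .
\end{equation}
The left-hand side also controls $\langle\psi,a\varphi\rangle$ for every unit vector $\psi$ with the same Hecke eigenvalues as $\varphi$. This includes the vectors of the representation generated by $\varphi$, from which microlocal lifts are built.

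\subsection{Quantum ergodicity for Hecke--Maass forms}

Let $\fa$ be a Cartan subspace for $G/K$, with Weyl group $W$ and root multiplicities $m_\alpha$. A \emph{Hecke--Maass form} is a right $K$-invariant Hecke eigenform $\varphi$ which is an eigenfunction of the invariant differential operators on $G/K$. It has a spectral parameter $\nu_\varphi\in\fa^*_{\mathbb C}/W$, normalized to be real in the tempered case. For $\nu\in\fa^*$, the Plancherel measure of the unit ball around $\nu$ is of order
$$D(\nu)=\prod_{\alpha>0}\bigl(1+|\langle\alpha,\nu\rangle|\bigr)^{m_\alpha},$$
so the expected number of forms in this ball is of order $VD(\nu)$.

\begin{theorem}\label{t:maass}
There exists $\delta>0$ such that the following holds for every $\Gamma$ and every $\nu\in\fa^*$. Let $\cF$ be an orthonormal family of Hecke--Maass cusp forms, each having a representative of its spectral parameter with $\|\Re\nu_\varphi-\nu\|\le1$. Then, for all $a\in L^\infty(X)$,
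$$\Var(\cF,a)\ll VD(\nu)\,N^{-\delta}(1+\|\nu\|)^{-\delta}\,\|a\|_\infty^2 .$$
If instead $\cF$ is an orthonormal family of Hecke--Maass cusp forms with Laplace eigenvalues at most $T^2$, where $T\ge1$, then
$$\Var(\cF,a)\ll VT^d\,(NT)^{-\delta}\,\|a\|_\infty^2 .$$
\end{theorem}

By Weyl's law, \eqref{e:classical} is therefore $O_\Gamma(T^{-\delta}\|a\|^2_\infty)$ for a Hecke basis of any compact quotient $\Gamma\bs G/K$. The same holds for the cusp forms on $\SL_n(\Z)\bs\SL_n(\R)/{\rm SO}(n)$, by \cite{Mu}. No regularity is asked of $a$, which may depend on $T$ and oscillate at the wavelength. The parameter $\nu$ may be singular, and the forms need not be tempered at any place.

\subsection{Quantum ergodicity for holomorphic forms}

Assume that $G/K$ is Hermitian. We realize it as a bounded domain $\mathcal D\subset\mathbb C^{d/2}$ on which $K$, the stabilizer of $0$, acts linearly and induces all rotations $z\mapsto e^{it}z$. Fix a smooth cocycle $j:G\times\mathcal D\to\mathbb C^\times$, holomorphic in $z$, some positive power of which is the reciprocal of the complex Jacobian of $z\mapsto gz$. A \emph{cusp form of weight} $k\ge1$ is a holomorphic function $F$ on $\mathcal D$ such that
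$$\varphi_F(g)=j(g,0)^{-k}F(g0)$$
is a cuspidal element of $L^2(X)$. We identify $F$ with $\varphi_F$. For $\bG=\Sp_{2n}$ we have $d=n(n+1)$, and the usual determinant cocycle gives the Siegel cusp forms after a Cayley transform.

\begin{theorem}\label{t:holo}
There exists $\delta>0$ such that for every $\Gamma$, every $k\ge1$, every orthonormal family $\cF$ of cuspidal Hecke eigenforms of weight $k$ and every $a\in L^\infty(X)$,
$$\Var(\cF,a)\ll Vk^{d/2}\,(Nk)^{-\delta}\,\|a\|_\infty^2 .$$
\end{theorem}

Because the two theorems are uniform in $a$, one exceptional set serves for all test functions. Below, $Z_F$ is the zero divisor of $F$ in $\mathcal D$, and $\omega=\frac i{2\pi}\partial\bar\partial\phi_0$ with $\phi_0(g0)=\log|j(g,0)|^2$.

\begin{corollary}\label{c:equi}
There exists $\delta'>0$ with the following property. Fix $\Gamma$. Let $\cF$ be an orthonormal family of Hecke--Maass cusp forms with Laplace eigenvalues at most $T^2$, or of cuspidal Hecke eigenforms of weight $k=T^2$. Then all but $O_\Gamma(T^{d-\delta'})$ elements of $\cF$ satisfy the following.
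\begin{enumerate}[(i)]
\item For every bounded Lipschitz function $a$ on $\Gamma\bs G/K$,
$$|\langle\varphi,a\varphi\rangle-\langle a\rangle|\le T^{-\delta'}\bigl(\|a\|_\infty+{\rm Lip}(a)\bigr).$$
\item In the holomorphic case, for every smooth compactly supported form $\eta$ of bidegree $(\frac d2-1,\frac d2-1)$ on $\mathcal D$,
$$\frac1k\int_{Z_F}\eta=\int_{\mathcal D}\omega\wedge\eta+O_{\Gamma,\eta}\bigl(k^{-\delta'/(d+2)}\bigr).$$
\end{enumerate}
\end{corollary}

Statement (i) gives equidistribution on balls of polynomially small radius. The space of Siegel cusp forms of weight $k$ for $\Sp_{2n}(\Z)$ has dimension of order $k^{n(n+1)/2}$ when $k$ is large and $nk$ is even. Hence, unconditionally and in every degree, the conjecture of Cogdell and Luo holds after discarding a proportion $O(k^{-\delta'/2})$ of any Hecke basis.

\subsection{Quantum ergodicity for localized families}

Both theorems come from one statement, in which the archimedean nature of the forms enters only through a test function. For $f\in C_c(G)$ we write $\Phi_f(g)=\int_Gf(gy)\overline{f(y)}\,dy$.

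\begin{definition}\label{d:loc}
Let $D>0$ and $T\ge1$. An orthonormal family $\cF\subset L^2(X)$ is $(D,T)$-localized if there are a place $v$ with $G_v$ non-compact and a function $f\in C_c^\infty(G)$, supported in $\{|g|\le1/20\}$, such that
\begin{enumerate}
\item[\rm(L1)] each $\varphi\in\cF$ is an eigenfunction of $\rho(f)$, with eigenvalue of modulus at least $1$;
\item[\rm(L2)] $|\Phi_f(g)|\le D(1+T|g|_v)^{-1/2}$ for all $g\in G$;
\item[\rm(L3)] $\|f(e^Y\cdot)-f\|_2^2\le DT^4\|Y\|^2$ for all $Y\in\fg$.
\end{enumerate}
\end{definition}

One should think of $D$ as the number of forms per unit volume and of $1/T$ as their wavelength. We show in Proposition~\ref{p:cusp} that such a family of cusp forms has $O(DV)$ elements.

\begin{theorem}\label{t:main}
There exists $\delta>0$ such that for every $\Gamma$, every $(D,T)$-localized family $\cF$ of cuspidal Hecke eigenforms on $X$ and every $a\in L^\infty(X)$,
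$$\Var(\cF,a)\ll DV\,(NT)^{-\delta}\,\|a\|_\infty^2 .$$
\end{theorem}

\subsection{Further discussion and open questions}

{\em The exponent.} Our $\delta$ is small and we have not computed it. For $\SL_2(\Z)$ and smooth observables, the bounds of \cite{LS95,LS03,Jung} are much stronger. The true order of the variance on other groups is not determined here.

\smallskip
{\em The exceptional set.} The method averages over a family, and does not exclude a sparse sequence of forms which fail to equidistribute. In particular we do not prove the conjecture of Cogdell and Luo for every eigenform.

\smallskip
{\em Necessity of the Hecke assumption.} Theorem~\ref{t:holo} fails for general orthonormal bases. Let $\Gamma$ be cocompact and torsion-free, and let $a\ne0$ be a real smooth function of mean zero on $\Gamma\bs\mathcal D$. In a basis which diagonalizes the Toeplitz operator of $a$ in weight $k$, the mean of $|\langle\varphi,a\varphi\rangle|^2$ tends to $\langle a^2\rangle>0$, by the Szeg\H o limit theorem \cite{BG}. For Laplace eigenfunctions on non-arithmetic manifolds, our method gives no improvement on \cite{Z}.

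\subsection{Organization of the paper}

Section~\ref{s:general} outlines the argument and bounds the variance by a sum of traces. These traces are evaluated in Section~\ref{s:trace}. Section~\ref{s:cusp} controls the mass in the cusps. Theorem~\ref{t:main} is proved in Section~\ref{s:proof}, and the other results are deduced from it in Section~\ref{s:appli}.

\section{Quantum variance and Hecke operators}\label{s:general}

\subsection{Proof ideas}

Take $\Gamma=\SL_2(\Z)$, ignore the cusp, and let $\langle a\rangle=0$. Let $T_p$ be the sum over the $p+1$ Hecke neighbors, divided by $\sqrt{p+1}$, and let $\cQ$ be the set of primes in $(L,2L]$. If $T_p\varphi=\chi_p\varphi$, then
$$\Bigl\langle\varphi,\sum_{p\in\cQ}T_paT_p\,\varphi\Bigr\rangle=\Bigl(\sum_{p\in\cQ}\chi_p^2\Bigr)\langle\varphi,a\varphi\rangle.$$
If we also include the operators at distance two in the Hecke trees, the factor on the right is $\gg|\cQ|$ for every $\varphi$. This is the amplification trick of Iwaniec and Sarnak \cite{IS}. Averages of the form $\sum PaP$ were introduced in quantum ergodicity by Brooks, Le Masson and Lindenstrauss \cite{BLL}. There $P$ runs over polynomials in one averaging operator, and only logarithmically many terms are available.

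The variance is now bounded by the mean over $p,p'\in\cQ$ of the trace of $\bar aT_pT_{p'}aT_pT_{p'}$ on the family. For $p\ne p'$, the pointwise square of the kernel of $T_pT_{p'}$ is the Markov operator $T_pT_{p'}/\sqrt{(p+1)(p'+1)}$. Its norm on functions of mean zero is $O(L^{-c})$, by bounds towards the Ramanujan conjecture. The terms $p=p'$ make up a proportion $1/|\cQ|$ of the total. The error in the trace identity comes from $O(L^C)$ non-central rational elements, and each of them contributes $O(L^C(NT)^{-c})$ relative to the size of the family. We can therefore take for $L$ a small power of $NT$.

\subsection{Estimates in the Hecke algebra}

For $p\in\cP$, choose a split maximal torus and a Borel subgroup containing it over $\Z_p$, and identify the based root datum with a fixed one. The double cosets of $K_p$ are the sets $K_p\theta(p)K_p$ with $\theta$ a dominant cocharacter. The functions
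$$\tau_{p,\theta}=\vol\bigl(K_p\theta(p)K_p\bigr)^{-1/2}\,\IND_{K_p\theta(p)K_p}$$
form an orthonormal basis of $\mathcal H_p$. We write $\tau^*(g)=\overline{\tau(g^{-1})}$, and we denote by $\lambda$ the regular representation of $\bG(\Q_p)$. The following facts are standard. For (ii) compare \cite{SV}, and for (iii) compare \cite{COU}.

\begin{lemma}\label{l:hecke}
There is a finite set $\Theta$ of non-zero dominant cocharacters such that, for all $p\in\cP$ not dividing $N$:
\begin{enumerate}[(i)]
\item for $\theta\in\Theta$ we have $\|\lambda(\tau_{p,\theta})\|_\op\ll1$, and the supports of $\tau_{p,\theta}$ and $\tau_{p,\theta}^*$ lie in $p^{-C}M_m(\Z_p)$;
\item every unital algebra homomorphism $\chi:\mathcal H_p\to\mathbb C$ satisfies $\sum_{\theta\in\Theta}|\chi(\tau_{p,\theta})|^2\gg1$;
\item for $\theta\in\Theta$ we have $\|\rho(|\tau_{p,\theta}|^2)_{|1^\perp}\|_\op\ll p^{-1/4}$, where $1^\perp\subset L^2(X)$ is the space of functions of mean zero.
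\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_0$ be the sum of the positive coroots, and let $\Theta$ be the set of non-zero dominant $\theta\le2\theta_0$ in the dominance order. It contains $\theta_0$.

(i) By the spherical Plancherel theorem, $\|\lambda(\tau_{p,\theta})\|_\op$ is the supremum of the Satake transform on the compact dual torus. Let $\varrho$ be the half-sum of the positive roots. By Macdonald's formula \cite{Mac}, the transform of $\IND_{K_p\theta(p)K_p}$ is $p^{\langle\varrho,\theta\rangle}$ times a Laurent polynomial whose coefficients are fixed polynomials in $1/p$. The double coset has volume at least $p^{2\langle\varrho,\theta\rangle}$, which gives the norm bound. The torus acts diagonally in some basis of $\Z_p^m$, with weights in a finite set independent of $p$. This gives the bound on the supports.

(ii) Put $\tau=\tau_{p,\theta_0}$. Since $-\theta_0$ is a Weyl conjugate of $\theta_0$, we have $\tau=\tau^*$ and $(\tau*\tau)(e)=1$. Hence
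$$\tau*\tau=\IND_{K_p}+\sum_{\theta\in\Theta}c_\theta\tau_{p,\theta},\qquad\sum_\theta|c_\theta|^2\le\|\tau*\tau\|_2^2\le\|\lambda(\tau)\|_\op^2\ll1 .$$
Let $\Sigma$ be the sum in (ii). Applying $\chi$ gives $1\le\Sigma+C\sqrt\Sigma$, so $\Sigma\gg1$.

(iii) The operator $\rho(|\tau_{p,\theta}|^2)$ is the average over the double coset. We have $\bG(\Q_p)=\prod_{w|p}\mathbf H(E_w)$ with $E_w=\Q_p$, and the average is a product of contractions, one for each $w$. Pick $w$ with $\theta_w\ne0$, and a root $\alpha$ of this factor with $n=\langle\alpha,\theta_w\rangle\ge1$. It suffices to bound the matrix coefficients of $\theta_w(p)$ between spherical unit vectors of mean zero in $L^2(\bG(\Q)\bs\bG(\A))$.

By strong approximation, the only $\mathbf H(E_w)$-invariant functions in this space are the constants. If $\mathbf H$ has absolute rank at least $2$, Oh's theorem \cite[Theorem 1.1]{Oh} bounds the coefficient by $(n+1)p^{-n/2}$ in every unitary representation without invariant vectors. Otherwise $\mathbf H$ is a form of $\SL_2$. The Jacquet--Langlands correspondence \cite{JL} and the Gelbart--Jacquet bound \cite{GJ} then show that the non-trivial spectrum has Satake parameters of modulus at most $p^{1/4}$. In this case the coefficient is $O((n+1)p^{-n/4})$.
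\end{proof}

\subsection{A general bound on the variance}

For $f\in C_c(G)$, the operator $\rho(f)$ has kernel $\mathcal K(x,y)=\sum_{\gamma\in\Gamma}f(x^{-1}\gamma y)$ on $X$. Unfolding gives
\begin{equation}\label{e:unfold}
\int_X\mathcal K(x,y)\overline{\mathcal K(x',y)}\,dy=\sum_{\gamma\in\Gamma}\Phi_f(x^{-1}\gamma x').
\end{equation}
By Bessel's inequality, every orthonormal family $\cF$ therefore satisfies
\begin{equation}\label{e:bessel}
\sum_{\varphi\in\cF}|\rho(f)\varphi(x)|^2\le\sum_{\gamma\in\Gamma}|\Phi_f(x^{-1}\gamma x)|.
\end{equation}
Note that $|\Phi_f|\le\|f\|_2^2$. If $f$ is supported in $\{|g|\le r\}$, then $\Phi_f$ is supported in $\{|g|\le2r\}$.

From now until the end of Section~\ref{s:proof}, $\cF$ is as in Theorem~\ref{t:main}, $f$ and $v$ are given by Definition~\ref{d:loc}, and $\Phi=\Phi_f$. Let $b$ be a bounded function with compact support in $X$. By \eqref{e:unfold}, $M=b\rho(f)$ is a Hilbert--Schmidt operator. For a Hecke operator $\rho(s)$ we set
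$$\mathcal T_b(s)=\langle M\rho(s),\rho(s)M\rangle_\HS={\rm Tr}\bigl(\rho(s)^*M^*\rho(s)M\bigr).$$

\begin{lemma}\label{l:general}
Let $\cQ\subset\cP$ be a finite non-empty set of primes not dividing $N$. Then
$$\sum_{\varphi\in\cF}\|\Pi_\varphi(b\varphi)\|_2^2\ll\frac1{|\cQ|^2}\sum_{i,j\in\cQ\times\Theta}|\mathcal T_b(\tau_j*\tau_i^*)|.$$
\end{lemma}

\begin{proof}
Let $P_j=\rho(\tau_j)$ and $B=\sum_jP_j^*bP_j$. If $P_j\varphi=\chi_j\varphi$, then $\Pi_\varphi P_j^*=(P_j\Pi_\varphi)^*=\bar\chi_j\Pi_\varphi$. Hence
$$\Pi_\varphi B\varphi=\Bigl(\sum_j|\chi_j|^2\Bigr)\Pi_\varphi(b\varphi).$$
Lemma~\ref{l:hecke}(ii) and (L1) give
$$|\cQ|^2\sum_\varphi\|\Pi_\varphi(b\varphi)\|_2^2\ll\sum_\varphi\|B\rho(f)\varphi\|_2^2\le\|B\rho(f)\|_\HS^2 .$$
Now $B\rho(f)=\sum_jP_j^*MP_j$, and $\langle P_j^*MP_j,P_i^*MP_i\rangle_\HS=\langle MP_jP_i^*,P_jP_i^*M\rangle_\HS$.
\end{proof}

\section{Trace estimates on congruence quotients}\label{s:trace}

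For $R\ge2$ we set
$$B_R=\{x\in G:\|x\|\le R\},\qquad X_R=\Gamma\bs\Gamma_1B_R\subset X.$$
For $x\in B_R$ we have $\|x^{-1}\|\ll R^{m-1}$ and $|x|\ll\log R$. Volume grows exponentially in $G/K$, so $B_R$ is covered by $O(R^C)$ sets $x_0\Omega_1$, where $x_0\in B_R$ and $\Omega_1=\{|y|\le1\}$.

\subsection{Fixed points of non-central elements}

Let $q$ be a positive integer prime to $N$, and let $\mathcal E_q$ be the set of non-central $\xi\in\bG(\Q)$ such that $q\xi$ has integer entries. This set is stable under conjugation by $\Gamma_1$. We write $\xi\in\Gamma\bmod N$ if $\xi$ is congruent modulo $N$ to an element of $\Gamma$, and we put
$$\Fix(\xi)=\frac1V\#\{\sigma\in\Gamma\bs\Gamma_1:\sigma\xi\sigma^{-1}\in\Gamma\bmod N\}.$$
The next lemma says that $\xi$ fixes few cosets, and almost fixes few points of the symmetric space. Estimates of this type are familiar from the trace formula, see \cite{FL2,MT}.

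\begin{lemma}\label{l:fix}
Let $\xi\in\mathcal E_q$ and $H=q\|\xi\|$. Then:
\begin{enumerate}[(i)]
\item $\Fix(\xi)\ll H^CN^{-c}$;
\item $\vol\{x\in B_R:|x^{-1}\xi x|_v\le\eta\}\ll(HR)^C\eta^c$ for $R\ge2$ and $0<\eta\le1$.
\end{enumerate}
\end{lemma}

We use two known results. Fix a lattice $\Lambda\subset\fg(\Q)$ such that each $\Lambda_p=\Lambda\otimes\Z_p$ is $K_p$-stable. For $x\in\bK$, let $\ell_p(x)$ be the supremum of the integers $n\ge0$ such that $(\Ad(x_p)-1)(\mathfrak i\cap\Lambda_p)\subset p^n\Lambda_p$ for some non-zero ideal $\mathfrak i$ of $\fg(\Q_p)$. Write $N=\prod p^{n_p}$. A theorem of Finis and Lapid (\cite[Section 5]{FL1}, \cite[Lemma 3.8]{FL2}), which we state in a slightly weakened form, provides $\e_0,\e_1>0$ such that for all $\Gamma$ and all $x\in\bK$,
\begin{equation}\label{e:FL}
\vol\{y\in\bK:y^{-1}xy\in\bK_\Gamma\}\ll\prod_{p|N,\ \ell_p(x)<\e_1n_p}p^{-\e_0n_p}.
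\end{equation}
Here $\bK$ has volume $1$. Secondly, let $\mathcal V$ be a finite-dimensional normed space of real-analytic functions on the connected group $G$. By \cite[Proposition 3.4]{KM} and compactness of $\Omega_1$, there is $c_{\mathcal V}>0$ such that
\begin{equation}\label{e:KM}
\vol\{y\in\Omega_1:|P(y)|\le\eta\}\ll_{\mathcal V}\eta^{c_{\mathcal V}}\qquad\text{for all }\eta>0\text{ and all }P\in\mathcal V\text{ of norm }1.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:fix}]
Let $\mathfrak h$ be the Lie algebra of $\mathbf H$, and fix an $E$-basis of $\fg(\Q)=\mathfrak h(E)$. The map $\Ad(\xi)-1$ is $E$-linear and non-zero. Its matrix entries are fixed polynomials of degree at most $m$ in the entries of $\xi$. Multiply a non-zero entry by $d_0q^m$, where $d_0$ is a fixed, sufficiently divisible integer. We obtain a non-zero algebraic integer $\varkappa\in E$, all of whose conjugates are $O(H^m)$.

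(i) Let $x\in\bK$ agree with $\xi$ at the primes dividing $N$. Since $\Gamma\bs\Gamma_1=\bK_\Gamma\bs\bK$, the left-hand side of \eqref{e:FL} equals $\Fix(\xi)$. Every non-zero ideal of $\fg(\Q_p)$ contains $\mathfrak h(E_w)$ for some $w|p$, and $\Lambda$ is commensurable with the $\mathcal O_E$-span of our basis. With a suitable $d_0$, it follows that for each $p|N$ we have $\varkappa\in p^{\ell_p(x)}\mathcal O_w$ for some $w|p$. Hence $\prod_{p|N}p^{\ell_p(x)}$ divides the norm of $\varkappa$, and so is $O(H^C)$. The primes omitted in \eqref{e:FL} therefore satisfy
$$\prod_{p|N,\ \ell_p(x)\ge\e_1n_p}p^{n_p}\le\prod_{p|N}p^{\ell_p(x)/\e_1}\ll H^C,$$
which proves (i).

(ii) The norm of $\varkappa$ is at least $1$ in absolute value, so each conjugate of $\varkappa$ has modulus $\gg H^{-C}$. Thus $\|\Ad(\xi_v)-1\|\gg H^{-C}$. It is enough to estimate the volume inside one set $x_0\Omega_1$ with $x_0\in B_R$. The element $g=(x_0^{-1}\xi x_0)_v$ satisfies $\|\Ad(g)-1\|\gg(HR)^{-C}$.

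Let $\mathcal W$ be the linear span of the matrices $yy^\top$, $y\in G_v$, on which $G_v$ acts by $\pi(g)P=gPg^\top$. The kernel of $\pi$ is the largest normal subgroup of $G_v$ contained in $K$. Since $G_v$ is non-compact with simple Lie algebra, this is the center. The image of $\pi$ is a connected semisimple linear group, hence is closed. So $\pi$ induces a closed embedding of $\Ad(G_v)$, and
$$\|\pi(g)-1\|\gg\min(1,\|\Ad(g)-1\|)\gg(HR)^{-C}.$$

Suppose now that $y\in\Omega_1$ and that $g'=y_v^{-1}gy_v$ satisfies $|g'|\le\eta$. Then
$$(\pi(g)-1)(y_vy_v^\top)=y_v(g'g'^\top-1)y_v^\top=O(\eta).$$
Normalizing a row of $\pi(g)-1$ of maximal norm, we obtain a linear form $\ell$ of norm $1$ on $\mathcal W$, independent of $y$, such that $|\ell(y_vy_v^\top)|\ll(HR)^C\eta$. We conclude by \eqref{e:KM}, applied to the space of functions $y\mapsto\ell(y_vy_v^\top)$ with $\ell\in\mathcal W^*$.
\end{proof}

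\subsection{Trace estimate for Hecke operators}

The following proposition is the counterpart of the trace estimate in \cite[Section 3.3]{BLS}. We denote by $Z$ the finite center of $\bG(\Q)$.

\begin{proposition}\label{p:trace}
Let $p,p'\in\cP$ be primes not dividing $N$, possibly equal, and let $s=\tau_{p,\theta}*\tau_{p',\theta'}^*$ with $\theta,\theta'\in\Theta$. If $b$ is supported in $X_R$ and $\|b\|_\infty\le1$, then
$$\mathcal T_b(s)=\Bigl(\sum_{z\in Z\cap\Gamma}\Phi(z)\Bigr)\bigl\langle b,\rho(|s|^2)b\bigr\rangle+O\bigl(\|s\|_2^2\,DV(pp'R)^C(NT)^{-c}\bigr).$$
\end{proposition}

\begin{proof}
We regard $s$ as a bi-$\bK_\Gamma$-invariant function on the finite adelic points of $\bG$, equal to the indicator of $\bK_\Gamma$ away from $p$ and $p'$. By strong approximation, for $x\in G$,
$$\rho(s)\varphi(x)=\sum_{\alpha}s(\alpha^{-1})\varphi(\alpha x),\qquad\|s\|_2^2=\sum_\alpha|s(\alpha^{-1})|^2,$$
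where $\alpha$ runs over representatives of $\Gamma\bs\bG(\Q)$. The kernels of $M\rho(s)=b\rho(s)\rho(f)$ and of $\rho(s)M$ are respectively
$$b(x)\sum_\beta s(\beta^{-1})\mathcal K(\beta x,y)\qquad\text{and}\qquad\sum_\alpha s(\alpha^{-1})b(\alpha x)\mathcal K(\alpha x,y).$$
We take their scalar product and integrate in $y$ using \eqref{e:unfold}. For fixed $\alpha$, the element $\xi=\alpha^{-1}\gamma\beta$ runs exactly once through $\bG(\Q)$, and $s(\beta^{-1})=s(\xi^{-1}\alpha^{-1})$. Therefore
\begin{equation}\label{e:exact}
\mathcal T_b(s)=\int_X\overline{b(x)}\sum_{\xi\in\bG(\Q)}\Phi(x^{-1}\xi x)\sum_\alpha s(\alpha^{-1})\overline{s(\xi^{-1}\alpha^{-1})}\,b(\alpha x)\,dx .
\end{equation}
All sums here are locally finite.

If $\xi$ contributes, then it lies in ${\rm supp}(s)\,{\rm supp}(s)^{-1}$. In particular it belongs to $\bK_\Gamma$ away from $p$ and $p'$, so that $\xi\in\Gamma\bmod N$. By Lemma~\ref{l:hecke}(i), $q\xi$ is integral, where $q$ is a fixed power of $pp'$.

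A central $\xi$ belongs to the maximal compact subgroups $K_p$ and $K_{p'}$. So it contributes only if $\xi\in\Gamma$, and then $s(\xi^{-1}\alpha^{-1})=s(\alpha^{-1})$. These elements give the main term.

For non-central $\xi$, the sum over $\alpha$ in \eqref{e:exact} has modulus at most $\|s\|_2^2$, by the Cauchy--Schwarz inequality. We write the points of $X_R$ as $\sigma x$ with $\sigma\in\Gamma\bs\Gamma_1$ and $x\in B_R$, and replace $\xi$ by $\sigma\xi\sigma^{-1}$. The total non-central contribution is then at most
$$\|s\|_2^2\,V\sum_{\xi\in\mathcal E_q}\Fix(\xi)\int_{B_R}|\Phi(x^{-1}\xi x)|\,dx .$$
The integral vanishes unless $\|\xi\|\ll R^m$, which leaves $O((qR)^C)$ terms. For each of them $\Fix(\xi)\ll(qR)^CN^{-c}$, by Lemma~\ref{l:fix}(i). By (L2), the integrand is at most $D$ everywhere, and at most $DT^{-1/4}$ where $|x^{-1}\xi x|_v>T^{-1/2}$. Lemma~\ref{l:fix}(ii) thus bounds the integral by $O(D(qR)^CT^{-c})$.
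\end{proof}

\section{Mass in the cusps}\label{s:cusp}

Proposition~\ref{p:trace} loses a power of $R$, so we need to know that little mass lies outside $X_R$. This is the only place where cuspidality and (L3) are used.

\begin{proposition}\label{p:cusp}
We have $|\cF|\ll DV$. Moreover, for $R\ge2$,
$$\vol(X\setminus X_R)\ll VR^{-c},\qquad\sum_{\varphi\in\cF}\int_{X\setminus X_R}|\varphi|^2\ll DV\bigl(R^{-c}+(NT)^{-c}\bigr).$$
\end{proposition}

\subsection{Reduction theory and a counting lemma}

Fix a maximal $\Q$-split torus and a minimal $\Q$-parabolic subgroup containing it. Let $S$ be the identity component of the real points of the torus, and let $S^+$ be the set of $t\in S$ with $\alpha(t)\ge1$ for all simple $\Q$-roots $\alpha$. For $t\in S^+$ we put
$$h(t)=\max_{\alpha\text{ simple}}\alpha(t),\qquad\Delta(t)=\prod_{\beta>0}\beta(t)^{\dim\fg_\beta}\ge h(t),$$
with $h=\Delta=1$ if $S$ is trivial. Finitely many rational translates of a Siegel set cover $\Gamma_1\bs G$ \cite[\S\S12--15]{Bo}. Hence there are a finite set $\mathcal C\subset\bG(\Q)$ and a compact set $\Omega\subset G$ such that, for $\Psi\ge0$ on $\Gamma_1\bs G$,
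\begin{equation}\label{e:siegel}
\int_{\Gamma_1\bs G}\Psi\ll\sum_{g_0\in\mathcal C}\int_{S^+}\sup_{y\in\Omega}\Psi(g_0ty)\,\frac{dt}{\Delta(t)} .
\end{equation}
In the rest of this section, $x=g_0ty$ with $g_0\in\mathcal C$, $t\in S^+$ and $y\in\Omega$. We abbreviate $h=h(t)$ and $\Delta=\Delta(t)$. Note that $\|x\|\ll h^C$.

If $u\in G$ is unipotent with singular values $e^{s_i}$, then ${\rm Tr}\,u=m$ and $\sum s_i=0$. Hence $\|u-1\|^2=\|u\|^2-m=\sum_i(e^{2s_i}-1-2s_i)$, and it follows that
\begin{equation}\label{e:unip}
|u|\asymp\|u-1\|\asymp\|\log u\|\qquad\text{for unipotent }u\text{ with }|u|\le1 .
\end{equation}

\begin{lemma}\label{l:count}
The set $\mathcal A=\{\gamma\in\Gamma_1:|x^{-1}\gamma x|\le1/3\}$ has $O(\Delta)$ elements.
\end{lemma}

\begin{proof}
Splitting $\mathcal A$ according to cosets of $\Gamma(3)$, it suffices to count the $\gamma\in\Gamma(3)$ with $|x^{-1}\gamma x|\le2/3$. The eigenvalues of such a $\gamma$ have modulus at most $e^{2/3}<2$. The integer matrix $(\gamma-1)/3$ then has all its eigenvalues in the open unit disc, so it is nilpotent and $\gamma$ is unipotent.

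The vector $Y=\Ad(g_0^{-1})\log\gamma$ lies in a fixed lattice of $\fg(\Q)$, which we may take to be a direct sum of lattices in the weight spaces of $S$. By \eqref{e:unip} we have $\|\Ad(t^{-1})Y\|\ll1$. So the component of $Y$ of weight $\beta$ has norm $O(\beta(t))$. This leaves $O(\beta(t)^{\dim\fg_\beta})$ possibilities if $\beta>0$, and $O(1)$ otherwise.
\end{proof}

\subsection{A pointwise bound}

By (L1) the elements of $\cF$ are continuous. We consider the $\Gamma_1$-invariant function
$$\mathcal B(x)=\frac1V\sum_{\sigma\in\Gamma\bs\Gamma_1}\ \sum_{\varphi\in\cF}|\varphi(\sigma x)|^2 .$$

\begin{lemma}\label{l:point}
We have $\mathcal B(x)\ll D\Delta\,\bigl(h^{-c}+(NT)^{-c}\,\IND_{h\le(2NT)^C}\bigr)$.
\end{lemma}

\begin{proof}
Let $\mathcal A_0=\{\gamma\in\Gamma_1:|x^{-1}\gamma x|\le1/10\}$. By (L1), (L2) and \eqref{e:bessel},
\begin{equation}\label{e:B}
\mathcal B(x)\le\frac DV\sum_\sigma\ \sum_{\gamma\in\mathcal A_0\cap\sigma^{-1}\Gamma\sigma}\bigl(1+T|x^{-1}\gamma x|_v\bigr)^{-1/2}.
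\end{equation}
This is $O(D\Delta)$ by Lemma~\ref{l:count}, which settles the case where $S$ is trivial. Otherwise let $\alpha$ be a simple root with $\alpha(t)=h$. Fix a non-zero rational vector $Y_\alpha\in\fg_\alpha$, scaled so that $u_n=\exp(n\Ad(g_0)Y_\alpha)$ lies in $\Gamma_1$ for all $n\in\Z$. Then
$$x^{-1}u_nx=\exp\bigl(nh^{-1}\Ad(y^{-1})Y_\alpha\bigr).$$
The $v$-component of $Y_\alpha$ is nilpotent, and it is non-zero because $Y_\alpha$ is rational. By \eqref{e:unip} there is $c_1>0$ such that
\begin{equation}\label{e:un}
\mathcal A_0u_n\subset\mathcal A\quad\text{and}\quad|x^{-1}u_nx|_v\gg|n|/h\qquad\text{for }|n|\le c_1h .
\end{equation}

\textbf{Step 1: a saving in $T$.} Let $\mathcal A_1$ be the set of $\gamma\in\mathcal A_0$ with $|x^{-1}\gamma x|_v\le T^{-1/2}$. Consider the subsets $\mathcal A_1u_n$ of $\mathcal A$, for $0\le n\le c_1h$. If the subsets of indices $n$ and $n'$ meet, then $u_{n-n'}\in\mathcal A_1^{-1}\mathcal A_1$, and \eqref{e:un} gives $|n-n'|\ll hT^{-1/2}$. Each element of $\mathcal A$ thus lies in $O(1+hT^{-1/2})$ of them, so $|\mathcal A_1|\ll\Delta(h^{-1}+T^{-1/2})$. The terms of \eqref{e:B} with $\gamma\notin\mathcal A_1$ are at most $T^{-1/4}$. Hence
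$$\mathcal B(x)\ll D\Delta\,(h^{-1}+T^{-1/4}).$$

\textbf{Step 2: a saving in $N$.} Let $J=\lfloor\min(c_1h,N^\e)\rfloor$, with $\e>0$ small and fixed. For $n\ge1$ the element $u_n$ is non-central and $\|u_n\|\ll n^m$. By Lemma~\ref{l:fix}(i), the proportion of $\sigma$ for which $\sigma^{-1}\Gamma\sigma$ contains one of $u_1,\dots,u_J$ is $O(J^CN^{-c})$. This is $O(N^{-\e})$ if $\e$ is small enough. For the other $\sigma$, the subsets $(\mathcal A_0\cap\sigma^{-1}\Gamma\sigma)u_n$ of $\mathcal A$, for $0\le n\le J$, are disjoint. So the inner sum in \eqref{e:B} has $O(\Delta/(J+1))$ terms, and
$$\mathcal B(x)\ll D\Delta\,(h^{-1}+N^{-\e}).$$
Since $\max(N,T)\ge(NT)^{1/2}$, the two steps give $\mathcal B(x)\ll D\Delta(h^{-1}+(NT)^{-c})$.

\textbf{Step 3: large heights.} Let $U_\alpha$ be the unipotent radical of the standard maximal $\Q$-parabolic subgroup attached to $\alpha$, and let $U=g_0U_\alpha g_0^{-1}$. Every root $\beta$ of $U_\alpha$ satisfies $\beta(t)\ge h$.

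The group $\Gamma(N)\cap U$ has index at most $N^{m^2}$ in the cocompact lattice $\Gamma_1\cap U$. Its cosets therefore have representatives of length at most $N^{m^2}$ in a fixed generating set. Norms of products grow polynomially in a unipotent group, so $\Gamma(N)\cap U$ has a fundamental domain $\mathcal U\subset U$ on which $\|\log u\|\ll N^C$. For $u\in\mathcal U$ we have
$$ux=xe^{Y_u},\qquad Y_u=\Ad(x^{-1})\log u,\qquad\|Y_u\|\ll N^C/h .$$
The function $\varphi(\sigma\,\cdot)$ is $\Gamma(N)$-invariant and cuspidal. Hence $\varphi(\sigma x)$ is the mean over $u\in\mathcal U$ of $\varphi(\sigma x)-\varphi(\sigma xe^{Y_u})$.

Assume that $h>(2NT)^{C'}$ with $C'$ large. Then $\|Y_u\|\le1/20$, so $f_u=f(e^{-Y_u}\cdot)-f$ is supported in $\{|g|\le1/10\}$. By (L1), $|\varphi(\sigma xe^{Y_u})-\varphi(\sigma x)|\le|\rho(f_u)\varphi(\sigma x)|$. We apply Jensen's inequality, then \eqref{e:bessel} to $f_u$, and finally Lemma~\ref{l:count} and (L3). This gives
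$$\sum_\varphi|\varphi(\sigma x)|^2\le|\mathcal A|\sup_{u\in\mathcal U}\|f_u\|_2^2\ll D\Delta\,T^4N^Ch^{-2}\le D\Delta\,h^{-1}.$$
Averaging over $\sigma$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:cusp}]
For $h_0\ge1$, the set $\{t\in S^+:h(t)\le h_0\}$ has measure $O((1+\log h_0)^{\dim S})$. Therefore $\int_{h\ge h_0}h^{-c}\,dt\ll h_0^{-c/2}$. We have $|\cF|=V\int_{\Gamma_1\bs G}\mathcal B$, which is $O(DV)$ by \eqref{e:siegel} and Lemma~\ref{l:point}.

If $x\notin\Gamma_1B_R$, then $\|x\|>R$ and so $h\gg R^c$. The other two bounds follow by applying \eqref{e:siegel} to the indicator of the complement of $\Gamma_1B_R$, and to its product with $\mathcal B$. In the last case a power of $\log(2NT)$ appears, and is absorbed by decreasing $c$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:proof}

The variance does not change when a constant is added to $a$. We may thus assume that $\langle a\rangle=0$ and $\|a\|_\infty\le1/2$. Set
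$$L=R=(NT)^\e,\qquad\cQ=\{p\in\cP:L<p\le2L,\ p\nmid N\},$$
where $\e>0$ will be fixed below. Since $\Var(\cF,a)\le|\cF|\ll DV$, we may assume that $NT$ is large in terms of $\e$. At most $1/\e$ primes larger than $L$ divide $N$, so Chebotarev's theorem gives $|\cQ|\gg L/\log L$.

Let $a_R$ be the mean of $a$ on $X_R$, and let $b=(a-a_R)\IND_{X_R}$. Then $b\in1^\perp$, $\|b\|_\infty\le1$ and $\|b\|_2^2\le V$. By Proposition~\ref{p:cusp} we have $|a_R|\ll R^{-c}$. Since $|a-b|\le|a_R|+\IND_{X\setminus X_R}$, the same proposition gives
\begin{equation}\label{e:trunc}
\Var(\cF,a)\ll\sum_{\varphi\in\cF}\|\Pi_\varphi(b\varphi)\|_2^2+DV\bigl(R^{-c}+(NT)^{-c}\bigr).
\end{equation}

We bound the sum by Lemma~\ref{l:general}. Let $s=\tau_{p,\theta}*\tau_{p',\theta'}^*$, with $p,p'\in\cQ$ and $\theta,\theta'\in\Theta$. If $p\ne p'$, then $s$ is a tensor product. Hence $\|s\|_2=1$ and
$$\rho(|s|^2)=\rho(|\tau_{p,\theta}|^2)\,\rho(|\tau_{p',\theta'}|^2)^*.$$
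By Lemma~\ref{l:hecke}(iii), this operator has norm $O(L^{-1/2})$ on $1^\perp$. If $p=p'$, then Lemma~\ref{l:hecke}(i) gives
$$\|\rho(|s|^2)\|_\op\le\|s\|_2^2\le\|\lambda(\tau_{p,\theta})\|_\op^2\ll1 .$$
Since $|\Phi|\le D$, Proposition~\ref{p:trace} yields in both cases
$$|\mathcal T_b(s)|\ll DV\bigl(\IND_{p=p'}+L^{-1/2}+(LR)^C(NT)^{-c}\bigr).$$
Inserting this in Lemma~\ref{l:general} and \eqref{e:trunc}, we obtain
$$\Var(\cF,a)\ll DV\Bigl(\frac{\log L}L+L^{-1/2}+R^{-c}+(LR)^C(NT)^{-c}\Bigr).$$
The constants $c$ and $C$ do not depend on $\e$. Choosing $\e=c/(4C)$ makes every term in the bracket $O((NT)^{-\delta})$ for some $\delta>0$. \qed

\section{Applications of the main result}\label{s:appli}

\subsection{Maass forms: proof of Theorem~\ref{t:maass}}

We recall the facts that we need on the spherical transform, see \cite[Chapter IV]{He} and \cite[Section 3]{DKV}. Let $\Xi_\zeta$ be the spherical function with parameter $\zeta$, and let $\tilde f(\zeta)=\int_Gf\,\Xi_\zeta$ for bi-$K$-invariant $f$. Then $\rho(f)\varphi=\tilde f(\nu_\varphi)\varphi$. If $\varrho$ is the half-sum of the positive restricted roots, then $\|\Im\nu_\varphi\|\le\|\varrho\|$, and the Laplace eigenvalue of $\varphi$ is at least $\|\Re\nu_\varphi\|^2$. The inversion formula reads $f=\int_{\fa^*}\tilde f(\zeta)\Xi_{-\zeta}\,d\mu_{\rm Pl}(\zeta)$, and $\mu_{\rm Pl}$ has density $O(D(\zeta))$. We also use the bound of Blomer and Pohl \cite[Theorem 2]{BP}, see also \cite{MT}:
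\begin{equation}\label{e:BP}
|\Xi_\zeta(g)|\ll\prod_v\bigl(1+\|\zeta_v\|\,|g|_v\bigr)^{-1/2}\qquad(\zeta\in\fa^*,\ |g|\le1).
\end{equation}

Let $\psi$ be the Fourier transform of a smooth function supported in the unit ball of $\fa$, with $\psi\ge0$ on $\fa^*$ and $\psi(0)=2$. Let $0<\e\le1/20$. By the Paley--Wiener theorem there is a smooth bi-$K$-invariant $f$, supported in $\{|g|\le\e\}$, with
$$\tilde f(\zeta)=\sum_{w\in W}\psi\bigl(\e(w\zeta-\nu)\bigr).$$
The gradient of $\psi$ is bounded on the tube $\|\Im\zeta\|\le\|\varrho\|$. Hence, for $\varphi\in\cF$,
$$\Re\tilde f(\nu_\varphi)\ge\sum_w\psi\bigl(\e(w\Re\nu_\varphi-\nu)\bigr)-O(\e)\ge2-O(\e).$$
We fix $\e$, independently of $\nu$, so that (L1) holds.

Let $T=1+\|\nu\|$, and choose a non-compact place $v$ with $\|\nu_v\|$ maximal. Let $\zeta\in\fa^*$, $w\in W$ and $\zeta'=w\zeta-\nu$. The Weyl group preserves $\|\zeta_v\|$ and $D(\zeta)$, so for $|g|\le1$ we have
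$$D(\zeta)\ll D(\nu)(1+\|\zeta'\|)^d,\qquad1+T|g|_v\ll(1+\|\zeta'\|)(1+\|\zeta_v\|\,|g|_v).$$
The function $\Phi_f=f*f^*$ has transform $|\tilde f|^2$ on $\fa^*$, and $\psi$ decays rapidly. The inversion formula and \eqref{e:BP} therefore give
$$|\Phi_f(g)|\ll D(\nu)(1+T|g|_v)^{-1/2}.$$
Finally, $f$ is left $K$-invariant, so the sum of the squared $L^2$ norms of its left derivatives along an orthonormal basis of $\fg$ is computed by the Casimir operator. Hence
$$\|f(e^Y\cdot)-f\|_2^2\le\|Y\|^2\int_{\fa^*}\bigl(\|\zeta\|^2+\|\varrho\|^2\bigr)|\tilde f(\zeta)|^2\,d\mu_{\rm Pl}(\zeta)\ll D(\nu)T^2\|Y\|^2 .$$
Thus $\cF$ is $(CD(\nu),1+\|\nu\|)$-localized, and Theorem~\ref{t:main} gives the first bound.

For the second bound we may assume $\delta<1$. Cover the ball of radius $T$ in $\fa^*$ by unit balls centered on a fixed lattice, and sum the first bound using $D(\nu)\ll(1+\|\nu\|)^{d-\dim\fa}$. \qed

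\subsection{Holomorphic forms: proof of Theorem~\ref{t:holo}}

Fix a smooth function $\psi\ge0$ supported in $[-1/400,1/400]$ with $\psi(0)=1$. We set
$$I_k=\int_G\psi(k|g|^2)\,dg\asymp k^{-d/2},\qquad f(g)=I_k^{-1}\,j(g,0)^k\,\psi(k|g|^2).$$
This function is smooth and supported in $\{|g|\le k^{-1/2}/20\}$.

Let $F$ have weight $k$ and let $x\in G$. The function $F_x(z)=j(x,z)^{-k}F(xz)$ is holomorphic, and the cocycle relation gives $\varphi_F(xg)=j(g,0)^{-k}F_x(g0)$. The image of the measure $\psi(k|g|^2)\,dg$ under $g\mapsto g0$ is invariant under the rotations $z\mapsto e^{it}z$. By the mean value property,
$$\rho(f)\varphi_F(x)=I_k^{-1}\int_GF_x(g0)\psi(k|g|^2)\,dg=F_x(0)=\varphi_F(x).$$
This is (L1).

The function $\phi_0(g0)=\log|j(g,0)|^2$ is well defined and smooth on $\mathcal D$. It is $K$-invariant, hence even, and it vanishes at $0$. Thus $\log|j(g,0)|=O(|g|^2)$ for $|g|\le1$, and $|j(g,0)|^k\ll1$ on the support of $f$. It follows that $f=O(k^{d/2})$ and that its first derivatives are $O(k^{d/2+1})$. Since the support has volume $O(k^{-d/2})$, we get
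$$\|f\|_2^2\ll k^{d/2},\qquad\|f(e^Y\cdot)-f\|_2^2\ll k^{d/2+2}\|Y\|^2 .$$
Moreover $\Phi_f$ is bounded by $\|f\|_2^2$ and is supported in $\{|g|\le k^{-1/2}\}$. So (L2) and (L3) hold with $D=Ck^{d/2}$ and $T=\sqrt k$, for any non-compact place $v$. Theorem~\ref{t:main} applies. \qed

\subsection{Mass and zero divisors: proof of Corollary~\ref{c:equi}}

In this subsection the implied constants may depend on $\Gamma$, and we may assume that $T$ is large. In both cases we know that $\Var(\cF,a)\ll T^{d-\delta}\|a\|_\infty^2$ for some $\delta>0$.

(i) Let $\mu$ be the normalized volume on $\Gamma\bs G/K$, and let $\mu_\varphi$ be the image of $|\varphi|^2dx$. Partition the image of $X_R$ into Borel sets $U_1,\dots,U_J$ of diameter at most $1/R$, with $J\ll R^C$. Let $U_0$ be the complement, so that $\mu(U_0)\ll R^{-c}$. If $\|a\|_\infty+{\rm Lip}(a)\le1$, then approximating $a$ by a step function gives
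$$|\langle\varphi,a\varphi\rangle-\langle a\rangle|\le\frac2R+2\mu(U_0)+e_\varphi,\qquad e_\varphi=\sum_{i=0}^J|\mu_\varphi(U_i)-\mu(U_i)|.$$
The right-hand side does not depend on $a$. By \eqref{e:var} and the Cauchy--Schwarz inequality, $\sum_\varphi e_\varphi^2\ll(J+1)^2T^{d-\delta}$. Take for $R$ a power of $T$ so small that this is $O(T^{d-\delta/2})$. Then $e_\varphi\le T^{-\delta/8}$ for all but $O(T^{d-\delta/4})$ forms, and (i) follows for a small enough $\delta'\in(0,1)$.

(ii) We use the potential-theoretic argument of Shiffman and Zelditch \cite{SZ}, applied to modular forms in \cite{Ru,JLS}, and keep track of the rate. Let $F$ satisfy (i). We fix a compact neighborhood of the support of $\eta$ in $\mathcal D$, and allow constants to depend on it. Put
$$u=\frac1k\log|F|^2-\phi_0,\qquad\text{so that}\qquad u(g0)=\frac1k\log|\varphi_F(g)|^2 .$$
By \eqref{e:bessel} we have $|\varphi_F|^2\ll k^{d/2}$ over our compact set. Hence $u\le\e_k$ there, with $\e_k\asymp(\log k)/k$.

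Let $r=T^{-\delta'/(d+2)}$, and let $B(z,r)$ be a Euclidean ball centered in the support of $\eta$. There is a function $0\le a\le1$ on $\Gamma\bs\mathcal D$, supported in the image of this ball, with ${\rm Lip}(a)\ll1/r$ and $\langle a\rangle\gg r^d$. By (i),
$$\langle\varphi_F,a\varphi_F\rangle\ge\langle a\rangle-O(r^{d+1})\ge\langle a\rangle/2.$$
So $|\varphi_F|^2\ge1/(2V)$ above some point $z_0\in B(z,r)$, and $u(z_0)\ge-O(1/k)$.

The function $u+\phi_0$ is subharmonic and $\phi_0$ is smooth. The mean of $u$ over $B(z_0,2r)$ is therefore at least $u(z_0)-O(r^2)$. This ball contains $B(z,r)$ and $\e_k-u\ge0$ on it, so the mean of $|u|$ over $B(z,r)$ is $O(\e_k+r^2)$. Covering the support of $\eta$ by $O(r^{-d})$ such balls, we find
$$\int_{{\rm supp}\,\eta}|u|\ll\e_k+r^2\ll k^{-\delta'/(d+2)}.$$
By the Poincar\'e--Lelong formula,
$$\frac1k\int_{Z_F}\eta-\int_{\mathcal D}\omega\wedge\eta=\frac i{2\pi}\int_{\mathcal D}u\,\partial\bar\partial\eta,$$
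and (ii) follows. \qed

\end{document}
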